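\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath, amsfonts, amsthm, amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{On the Hausdorff measure of Julia sets\\ with a recurrent critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when a Julia set has positive Hausdorff measure in its own dimension. Sullivan, Denker and Urba\'nski answered this for maps with no recurrent critical point in the Julia set. We treat the recurrent case in two settings. For every real quadratic polynomial whose Julia set has zero area, and for every topological Collet--Eckmann rational map whose Julia set is not the sphere, the Hausdorff measure vanishes if and only if the Julia set contains a recurrent critical point. In particular it vanishes for the Feigenbaum polynomial, and for almost every parameter in the boundary of the Mandelbrot set with respect to harmonic measure.

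The proof adapts an exhaustion argument of Farkas and Fraser to show that Hausdorff measure and Hausdorff content are comparable on these Julia sets. We also obtain results on Ahlfors regularity, porosity and packing measure.
\\ \\
\emph{AMS Classification 2020:} primary: 37F35, secondary: 28A78, 37F10, 37F25.\\
\emph{Keywords}: Julia set, Hausdorff measure, Hausdorff content, Collet--Eckmann map, porosity.
\end{abstract}

\section{Introduction}

Once the Hausdorff dimension of a set is known, the next thing to ask is whether the corresponding Hausdorff measure is positive and finite. For Julia sets this question goes back to Sullivan \cite{Su}, who showed that the answer is yes for hyperbolic rational maps. It has been completely understood since 1994 for maps with no recurrent critical point in the Julia set \cite{U}. However, typical non-hyperbolic maps do have such a critical point. Their dimension theory is now well developed, but to our knowledge the question of Hausdorff measure has remained open. In this article we answer it for the real quadratic family and for the topological Collet--Eckmann rational maps.

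\subsection{Julia sets and conformal measures}

Throughout, $f$ is a rational map of degree $d \geq 2$ whose Julia set $J$ is not the whole sphere. After a M\"obius change of coordinates we may assume $J \subset \C$, and we use the Euclidean metric. Write $h = \dim_{\mathrm H} J$, and let $P$ be the closure of the forward orbits of the critical values, omitting $\infty$ if $f$ is a polynomial. A point $x$ is \emph{recurrent} if $f^n(x) \to x$ along a sequence $n \to \infty$. We write $\HH^h$, $\HH^h_\varepsilon$ and $\HH^h_\infty$ for Hausdorff measure, its $\varepsilon$-approximation and Hausdorff content. The notation $a \lesssim b$ means $a \leq Cb$ with $C$ depending only on $f$ and the measure under discussion, and $a \asymp b$ means $a \lesssim b \lesssim a$.

A finite non-zero measure $m$ on $J$ is \emph{$t$-conformal} if $m(f(E)) = \int_E |f'|^t \, dm$ for every Borel set $E$ on which $f$ is injective. Splitting a set into pieces on which $f^n$ is injective gives
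\begin{equation} \label{conf}
m(f^n(E)) \ \leq \ m(E) \, \sup_{E \cap J} |(f^n)'|^t
\end{equation}
for all Borel sets $E$. If $0<\HH^h(J)<\infty$, then $\HH^h|_J$ is $h$-conformal. We will use the following two theorems.
\begin{itemize}
\item[(A)] \cite{DU1,P1} Every rational map has a $t$-conformal measure with $0<t \leq h$. One can take $t$ to be the hyperbolic dimension.
\item[(B)] \cite{Su,DU2,U} If no critical point in $J$ is recurrent, then $0<\HH^h(J)<\infty$, except when $f$ has a parabolic cycle and $h<1$.
\end{itemize}

The following elementary fact links Hausdorff content to the measure of discs.

\begin{lma} \label{basic}
Suppose $\HH^h(J)<\infty$. Then $\HH^h(E) \lesssim \HH^h_\infty(E)$ for all $E \subseteq J$ if and only if $\HH^h(J \cap B(x,\rho)) \lesssim \rho^h$ for all $x \in J$ and all $\rho$ below a fixed threshold.
\end{lma}

\begin{proof}
A disc of radius $\rho$ has content at most $(2\rho)^h$, which gives one direction. For the other, the bound for discs extends to all radii since $\HH^h(J)<\infty$. Hence $\HH^h(J \cap U) \lesssim \diam(U)^h$ for every set $U$, and we sum this over a cover of $E$.
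\end{proof}

\section{Main results: recurrence forces $\HH^h(J)=0$}

Our first result concerns the polynomials $f_c(z) = z^2+c$, whose Julia sets we denote by $J_c$. It requires no assumption on the combinatorics or on the growth of derivatives.

\begin{thm} \label{real}
Let $c \in \mathbb{R}$ and $h = \dim_{\mathrm H} J_c$. If $J_c$ has zero area and the critical point $0$ is a recurrent point of $J_c$, then $\HH^h(J_c) = 0$. In every other case $0<\HH^h(J_c)<\infty$.
\end{thm}

Theorem \ref{real} is deduced in Section \ref{ahlfors}. The area is zero whenever $h<2$, and whenever $f_c$ is not infinitely renormalisable \cite{L1}. We do not decide whether a real parameter of positive area exists.

Our second result concerns rational maps of any degree. The map $f$ is \emph{topological Collet--Eckmann} (TCE) if there are $\lambda>1$ and $C_0, r_0>0$ such that
\begin{equation} \label{shrink}
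\diam W \ \leq \ C_0 \lambda^{-n}
\end{equation}
for all $x \in J$, all $n \geq 0$ and every component $W$ of $f^{-n}(B(x,r_0))$. This is one of several equivalent definitions, see \cite{PRS}. Every Collet--Eckmann map is TCE. A TCE map has no parabolic cycles and, as $J$ is not the sphere, it has $h<2$, see \cite{PR,PRS}.

\begin{thm} \label{tce}
Let $f$ be a TCE rational map. Then $\HH^h(J)>0$ if and only if no critical point in $J$ is recurrent.
\end{thm}

The proof is in Section \ref{tceproof}. In both theorems the non-recurrent case is (B), and the new part is the converse. The closest earlier results we know of are as follows. Conformal measures and dimension for these maps were studied by Przytycki \cite{P2} and by Przytycki and Rivera-Letelier \cite{PRL}, and for Feigenbaum maps by Avila and Lyubich \cite{AL}. Rivera-Letelier \cite{RL} characterised the absence of parabolic cycles and recurrent critical points by the doubling property of a different measure, the measure of maximal entropy.

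Our starting point is an idea of Farkas and Fraser \cite{FF}. They exhausted a self-similar set, up to a null set, by disjoint copies of itself and placed the same efficient cover on every copy. This shows that Hausdorff measure equals Hausdorff content, so that a set of positive measure cannot contain even one disc that is too heavy. A version up to constants for self-conformal sets was proved in \cite{AKT}. Recurrence destroys the bounded distortion on which those arguments rest, but we show that an exhaustion is still possible.

Call a polynomial \emph{thin} if $J$ is connected and has zero area, there are no bounded Fatou components, and $P \neq J$.

\begin{thm} \label{content}
Let $f$ be a TCE rational map or a thin polynomial. Then there is an $h$-conformal measure, $\HH^h(J)<\infty$, and
\[
\HH^h_\infty(E) \ \leq \ \HH^h(E) \ \lesssim \ \HH^h_\infty(E) \qquad \text{for all } E \subseteq J.
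\]
If $f$ is thin, then every $h$-conformal measure $m$ satisfies $m(B(x,r)) \gtrsim r^h$ for all $x \in J$ and $r \leq 1$.
\end{thm}

Theorem \ref{content} is proved in Sections \ref{exhaustsec} and \ref{contentproof}. For TCE maps the existence of the $h$-conformal measure is known \cite{P2,PRL}. The use of zero area in the thin case follows an idea of Bishop \cite{B}, which was applied to Feigenbaum maps in \cite{AL}.

\section{Ahlfors regularity and porosity} \label{ahlfors}

The set $J$ is \emph{Ahlfors regular} if $\HH^h(J \cap B(x,r)) \asymp r^h$ for all $x \in J$ and $r \leq 1$. It is \emph{porous} if there is $\alpha>0$ such that every disc, of radius $r$ say, contains a disc of radius $\alpha r$ disjoint from $J$. A planar set is porous if and only if its Assouad dimension $\dim_{\mathrm A}$ is less than $2$, see \cite{Lu}. An Ahlfors regular set has equal Hausdorff and Assouad dimensions.

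\begin{cor} \label{thincor}
Let $f$ be a thin polynomial. If $\HH^h(J)>0$, then $J$ is Ahlfors regular and porous.
\end{cor}

\begin{proof}
The upper bound follows from Theorem \ref{content} and Lemma \ref{basic}. The lower bound is the last part of Theorem \ref{content} with $m = \HH^h|_J$. Since $J$ has zero area and $\HH^h(J)>0$, we have $\dim_{\mathrm A} J = h<2$.
\end{proof}

\begin{thm} \label{nonporous}
Let $c \in \mathbb{R}$ and suppose that $0$ is a recurrent point of $J_c$. Then $J_c$ is not porous.
\end{thm}

The proof is in Section \ref{realproof}. For infinitely renormalisable maps of bounded type the result follows from McMullen's theorem that the critical point is a deep point of the Julia set \cite{Mc2}. Related annular structures, for parameters typical for harmonic measure, appear in work of Graczyk and \'Swi\k{a}tek \cite{GS3}.

\begin{proof}[Proof of Theorem \ref{real}]
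If $J_c$ has positive area there is nothing to prove. If $0$ is not a recurrent point of $J_c$ we apply (B), noting that for parabolic parameters $J_c$ is connected and so $h \geq 1$.

Now let $0 \in J_c$ be recurrent and let $J_c$ have zero area. Then $J_c$ is connected and $c>-2$, so $J_c \not\subset \mathbb{R}$, whereas $P \subset \mathbb{R}$. An attracting or parabolic cycle in $\C$ would attract $0$, and the boundary of a Siegel disc would lie in $P$. Thus there are no bounded Fatou components and $f_c$ is thin. Corollary \ref{thincor} and Theorem \ref{nonporous} now give $\HH^h(J_c)=0$.
\end{proof}

For TCE maps we will prove the following stronger form of Theorem \ref{tce}. It parallels \cite[Corollary 3.2]{FF}, with non-recurrence in the role of the weak separation property.

\begin{thm} \label{equiv}
For a TCE rational map the following are equivalent:
\begin{itemize}
\item[(1)] $\HH^h(J)>0$
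\item[(2)] no critical point in $J$ is recurrent
\item[(3)] $J$ is Ahlfors regular
\item[(4)] $\dim_{\mathrm A} J = h$
\item[(5)] $J$ is porous.
\end{itemize}
In particular, $\dim_{\mathrm A} J$ is either $h$ or $2$.
\end{thm}

\section{Examples where $\HH^h(J)=0$ and open questions}

\textbf{The Feigenbaum polynomial:} At the limit of the period doubling cascade the critical point is recurrent, and Dudko and Sutherland \cite{DS} proved that $h<2$. Hence $\HH^h(J_c)=0$ by Theorem \ref{real}.
\\ \\
\textbf{Typical real parameters:} For Lebesgue almost every non-hyperbolic $c \in [-2,1/4]$, the map $f_c$ is Collet--Eckmann and its critical point is recurrent \cite{AM}. Thus, for almost every real $c$, we have $\HH^h(J_c)>0$ if and only if $f_c$ is hyperbolic.
\\ \\
\textbf{Typical complex parameters:} For almost every $c$ in the boundary of the Mandelbrot set with respect to harmonic measure, $f_c$ is Collet--Eckmann \cite{GS1,Sm} and the critical orbit is dense in $J_c$, see \cite{GS2}. Hence $\HH^h(J_c)=0$ by Theorem \ref{tce}.
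\\ \\
Our results do not cover every rational map. In particular they say nothing about Siegel discs. The quadratic polynomial with a golden mean Siegel disc has a recurrent critical point and yet a porous Julia set \cite{Mc3}, so a different method would be needed there.

\begin{ques}
Does the Julia set of the golden mean Siegel polynomial have positive Hausdorff measure in its dimension?
\end{ques}

\section{Packing measure}

When the Hausdorff measure vanishes one may hope that the packing measure $\mathcal{P}^h$ takes its place. This is the case for every real Collet--Eckmann quadratic polynomial with $0 \in J_c$, since these are thin.

\begin{prop}
If $f$ is a thin polynomial, then $\mathcal{P}^h(J)<\infty$. If $f$ is also TCE, then $\mathcal{P}^h(J)>0$.
\end{prop}

\begin{proof}
By the last part of Theorem \ref{content}, disjoint discs centred in $J$ with radii $r_i \leq 1$ satisfy $\sum r_i^h \lesssim 1$. This proves finiteness.

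If $f$ is TCE, then by \cite{PRL} there is an $h$-conformal measure $m$ carried by the conical points. These are the points $x$ for which a disc of some fixed radius about $f^n(x)$ pulls back univalently to $x$ for infinitely many $n$. At such a point Koebe's theorem and conformality give $\liminf_{r \to 0} m(B(x,r))/r^h<\infty$. Positivity follows from \cite[Theorem 6.11]{Ma}.
\end{proof}

\begin{ques}
Is $\mathcal{P}^h(J)$ finite for every TCE map?
\end{ques}

\section{Proofs}

Fix $\eta>0$ such that the closed $\eta$-neighbourhood of $J$ contains no poles of $f$, and no critical points other than those in $J$. Let $L \geq 2$ bound $|f'|$ on this neighbourhood, so that $f(B(x,r)) \subseteq B(f(x),Lr)$ for $x \in J$ and $r \leq \eta$.

\subsection{An exhaustion lemma for Julia sets} \label{exhaustsec}

For $\kappa>0$ let $\mathcal{G}_\kappa$ be the family of holomorphic functions $G$ on the unit disc $\D$ with
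\[
G(0)=0, \qquad |G| \leq 1, \qquad \max_{|w| \leq 1/2} |G(w)| \geq \kappa.
\]
This family is compact and contains no constant functions. By Hurwitz's theorem and the Schwarz--Pick lemma, there is $b(\kappa)>0$ such that every $G \in \mathcal{G}_\kappa$ satisfies
\begin{equation} \label{family}
G(B(0,1/4)) \supseteq B(0,b(\kappa)) \qquad \text{and} \qquad |G'| \leq 2 \text{ on } B(0,1/2).
\end{equation}
A disc $B(y,r)$ with $y \in J$ is \emph{$\kappa$-good} if, for some $n$, the function $G(w) = (f^n(y+rw)-f^n(y))/\eta$ belongs to $\mathcal{G}_\kappa$. In this subsection $\kappa$ is fixed, and implied constants may depend on it.

Choose $p$ such that $f^p(B(y',\eta \, b(\kappa))) \supseteq J$ for all $y' \in J$. If $B(y,r)$ is $\kappa$-good, then $f^{n+p}(B(y,r/4)) \supseteq J$, and $|(f^{n+p})'| \leq 2\eta L^p/r$ on $J \cap B(y,r/4)$. By (\ref{conf}), any $t$-conformal measure $m$ therefore satisfies
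\begin{equation} \label{lower}
m(B(y,r)) \ \gtrsim \ r^t \qquad \text{for every $\kappa$-good disc } B(y,r).
\end{equation}

We first show that any small disc can be copied into any good disc. The loss of density is bounded independently of both discs.

\begin{lma} \label{copy}
There are $\rho_0, b_1>0$ with the following property. Let $m$ be $h$-conformal, $x \in J$ and $\rho \leq \rho_0$. Then every $\kappa$-good disc $B(y,r)$ contains a closed disc $B'$ of radius $\sigma \gtrsim \rho r$ such that
\[
\frac{m(B')}{\sigma^h} \ \geq \ b_1^h \, \frac{m(B(x,\rho))}{\rho^h}.
\]
\end{lma}

\begin{proof}
Let $F(w) = f^{n+p}(y+rw) = f^p(f^n(y)+\eta G(w))$, and choose $w_0$ with $|w_0| \leq 1/4$ and $F(w_0)=x$. Put $s_0 = L^{-p}/4$ and
\[
\phi(w) = \frac{F(w_0+s_0w)-x}{\eta}, \qquad M(s) = \max_{|w| \leq s} |\phi(w)|.
\]
Since $y+rw_0 \in J$, it follows from (\ref{family}) that $\phi$ is holomorphic on $\D$ with $|\phi| \leq 1$ and $\phi(0)=0$. The data $(G, f^n(y), w_0)$ range over a compact set and $\phi$ is never constant. Hence $M(1/4) \geq \kappa_1$ for a uniform $\kappa_1>0$.

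By Hadamard's three circles theorem, for $s \leq 1/4$ we have
\[
\frac{M(2s)}{M(s)} \ \leq \ \frac{M(1/2)}{M(1/4)} \ \leq \ \frac{1}{\kappa_1}.
\]
Thus $w \mapsto \phi(2sw)/M(2s)$ belongs to $\mathcal{G}_{\kappa_1}$. With $b_1 = b(\kappa_1)$, (\ref{family}) gives
\[
\phi(B(0,s)) \supseteq B(0,b_1M(2s)) \qquad \text{and} \qquad |\phi'| \leq M(2s)/s \text{ on } B(0,s).
\]
Let $\rho_0 = \eta b_1 \kappa_1$ and choose $s \leq 1/4$ with $\eta b_1 M(2s) = \rho$. The Schwarz lemma gives $M(2s) \leq 2s$, so $s \gtrsim \rho$. Put $\sigma = s s_0 r$. Then $f^{n+p}$ maps $B(y+rw_0,\sigma)$ over $B(x,\rho)$, with derivative at most $\rho/(b_1\sigma)$. By (\ref{conf}), the closure of $B(y+rw_0,\sigma)$ is the required disc.
\end{proof}

We will work under the following hypothesis.
\begin{itemize}
\item[($*$)] For every $y \in J$ there are arbitrarily small $r$ such that $B(y,r)$ contains disjoint $\kappa$-good discs whose radii satisfy $\sum_i r_i^2 \gtrsim r^2$.
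\end{itemize}
For $t \leq 2$, the radii in ($*$) also satisfy
\begin{equation} \label{sum}
\sum_i r_i^t \ \geq \ r^{t-2} \sum_i r_i^2 \ \gtrsim \ r^t.
\end{equation}
The next lemma is our substitute for the exhaustion lemma of \cite{FF}.

\begin{lma} \label{exhaust}
Assume \emph{($*$)} and $0<\HH^h(J)<\infty$, and write $\mu = \HH^h|_J$. Let $x \in J$ and $\rho \leq \rho_0$, and suppose that $\Theta = \mu(B(x,\rho))/\rho^h$ is positive. Then for every $\varepsilon>0$ there are countably many disjoint closed discs $B_i$, of radii $\sigma_i<\varepsilon$, such that
\[
\mu(B_i) \ \geq \ b_1^h \, \Theta \, \sigma_i^h \quad \text{for all } i \qquad \text{and} \qquad \mu\Big(J \setminus \bigcup_i B_i\Big) = 0.
\]
\end{lma}

\begin{proof}
Call a closed disc of radius $\sigma<\varepsilon$ \emph{heavy} if its measure is at least $b_1^h \Theta \sigma^h$. By the upper density theorem \cite[Theorem 6.2]{Ma}, $\mu$-almost every $y$ satisfies $\mu(\overline{B}(y,r)) \leq 5r^h$ for all small $r$. Combine this with ($*$), (\ref{sum}) and Lemma \ref{copy}. We obtain $\gamma \in (0,1)$, depending on $\rho$ and $\Theta$, such that for almost every $y$ there are arbitrarily small $r$ for which $\overline{B}(y,r)$ contains disjoint heavy discs of total measure at least $\gamma \mu(\overline{B}(y,r))$.

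Let $V$ be an open set. By the Vitali covering theorem for Radon measures \cite[Theorem 2.8]{Ma}, almost all of $V$ is covered by disjoint discs $\overline{B}(y,r) \subset V$ of this kind. Hence $V$ contains finitely many disjoint heavy discs of total measure at least $\gamma\mu(V)/2$. Removing them leaves an open set, to which the same argument applies. Starting from $V=\C$, the set left after $k$ steps has measure at most $(1-\gamma/2)^k \mu(J)$. The discs removed over all steps are as required.
\end{proof}

\begin{prop} \label{general}
Assume \emph{($*$)}. Then there is an $h$-conformal measure, $\HH^h(J)<\infty$, and $\HH^h(E) \lesssim \HH^h_\infty(E)$ for all $E \subseteq J$.
\end{prop}

\begin{proof}
Let $m$ be the $t$-conformal measure from (A). By ($*$), (\ref{lower}) and (\ref{sum}), every $y \in J$ has arbitrarily small $r$ with $m(B(y,r)) \gtrsim r^t$. The $5r$-covering theorem gives $\HH^t(J)<\infty$. Since $t \leq h$, it follows that $t=h$.

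The last claim is trivial if $\HH^h(J)=0$. Otherwise, in the notation of Lemma \ref{exhaust},
\[
\HH^h_{2\varepsilon}(J) \ \leq \ \sum_i (2\sigma_i)^h \ \leq \ \frac{4}{b_1^h \Theta} \sum_i \mu(B_i) \ = \ \frac{4}{b_1^h \Theta} \, \HH^h(J).
\]
Letting $\varepsilon \to 0$ yields $\Theta \leq 4b_1^{-h}$. Now apply Lemma \ref{basic}.
\end{proof}

\subsection{Proof of Theorem \ref{content}} \label{contentproof}

We verify ($*$) for both classes of maps. For a TCE map, decrease $r_0$ so that $Lr_0 \leq \eta$ and all the components $W$ in (\ref{shrink}) have diameter less than $\eta$. This is possible by (\ref{shrink}) for large $n$, and by continuity for the remaining $n$.

\begin{lma} \label{goodscales}
Let $f$ be TCE. There are $\kappa, T_0>0$ such that, for all $x \in J$ and $T \geq T_0$, the disc $B(x,e^{-j})$ is $\kappa$-good for all but at most $T/8$ of the integers $j \in [0,T]$.
\end{lma}

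\begin{proof}
Fix $j_0 \geq 1$ with $e^{-j_0} \leq r_0$. For $j \geq j_0$ let $n_j \geq 1$ be the least $n$ with $f^n(B(x,e^{-j})) \not\subseteq B(f^n(x),r_0)$. The sequence $n_j$ is non-decreasing, and (\ref{shrink}) gives $n_j \leq Aj$ for an integer $A$ independent of $x$. Hence $n_{j+1}-n_j>10A$ for at most $(T+1)/10$ values $j \leq T$.

Let $j$ be any other value and put $n=n_j$. By minimality, $f^n(B(x,e^{-j})) \subseteq B(f^n(x),\eta)$. On the other hand $f^n(B(x,e^{-j-1})) \not\subseteq B(f^n(x),r_0L^{-10A})$, since otherwise $n_{j+1}>n+10A$. So $B(x,e^{-j})$ is $\kappa$-good with $\kappa = r_0L^{-10A}/\eta$.
\end{proof}

For a thin polynomial, choose $R_0$ such that $J \subset B(0,R_0-2)$ and $|f(w)| \geq 2|w|$ whenever $|w| \geq R_0-1$. Let
\[
X \ = \ \Big\{ w : R_0 \leq |w| \leq \max_{|z| \leq R_0}|f(z)| \Big\}.
\]
Every $z \in B(0,R_0) \setminus J$ escapes to infinity, and so has an iterate in $X$.

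\begin{lma} \label{cells}
Let $f$ be thin. There are $\kappa, C>0$ with the following property. Let $z \in B(0,R_0) \setminus J$, let $f^n(z) \in X$ and put $s(z) = |(f^n)'(z)|^{-1}$. Then $s(z) \asymp \dist(z,J)$, and $B(z,Cs(z))$ contains a $\kappa$-good disc of radius $s(z)/C$.
\end{lma}

\begin{proof}
We have $P \subsetneq J$, so we may fix $w_* \in J \setminus P$. The open set $\C \setminus P$ is connected, as it contains the connected set $\C \setminus J$ as a dense subset. Each point of $X$ therefore lies, together with $w_*$, in a simply connected domain disjoint from $P$. By compactness there are finitely many such domains $D_i$, and compact sets $X_i \subset D_i$, such that the $X_i$ cover $X$.

Suppose $f^n(z) \in X_i$, and let $g$ be the univalent branch of $f^{-n}$ on $D_i$ which sends $f^n(z)$ to $z$. Koebe's theorem gives $|g'(w_*)| \asymp s(z)$ and $|g(w_*)-z| \lesssim s(z)$. Since $g(w_*) \in J$, we get $\dist(z,J) \lesssim s(z)$. A disc of fixed radius about $f^n(z)$ lies in $D_i \setminus J$, and so $\dist(z,J) \gtrsim s(z)$ by the $1/4$-theorem.

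Finally, fix $\eta' \leq \eta$ with $B(w_*,\eta') \subseteq D_i$ for all $i$. For a large constant $C$, the disc $B(g(w_*),s(z)/C)$ lies in $g(B(w_*,\eta'))$. The derivative of $f^n$ at its centre is comparable to $1/s(z)$, so by Cauchy's estimate this disc is $\kappa$-good for a uniform $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{content}]
For TCE maps, Lemma \ref{goodscales} gives ($*$) with a single disc.

Let $f$ be thin, $y \in J$ and $r \leq 1$. By Lemma \ref{cells} there is a constant $\alpha>0$ such that $B(z,Cs(z)) \subseteq B(y,r)$ for all $z \in B(y,\alpha r) \setminus J$. Since $J$ has zero area, these discs cover almost all of $B(y,\alpha r)$. The $5r$-covering theorem provides a disjoint subfamily with $\sum_i s(z_i)^2 \gtrsim r^2$, and each member contains a $\kappa$-good disc of radius $s(z_i)/C$. Thus ($*$) holds, and it does so for every $r \leq 1$.

Proposition \ref{general} now gives the first part of the theorem. The last part follows from (\ref{lower}) and (\ref{sum}).
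\end{proof}

\subsection{Annuli with coverings of high degree}

For an integer $R \geq 4$, an \emph{$R$-annulus} is a set
\[
\mathcal{A} \ = \ \{ w : \rho e^{-4R} < |w-x| < \rho e^{4R} \}, \qquad x \in J, \quad \rho e^{4R} \leq \tfrac12 \diam J,
\]
such that some iterate $f^n$ maps some domain in $\C$ onto $\mathcal{A}$ as an unbranched covering of degree at least $2R$. Lifting such an annulus spreads $R$ scales of $J$ over a square of side $R$, which makes $J$ look two-dimensional.

\begin{lma} \label{annuli}
\emph{(i)} If $R$-annuli exist for arbitrarily large $R$, then $J$ is not porous.

\noindent \emph{(ii)} Let $\mu$ be $h$-conformal with $\mu(E) \lesssim \diam(E)^h$ for all Borel sets $E$. Then for every $R$-annulus
\[
\int_{\rho e^{-R} < |w-x| \leq \rho} \frac{d\mu(w)}{|w-x|^{h}} \ \lesssim \ R^{h-1}.
\]
\end{lma}

\begin{proof}
Let $\zeta_0 = \log \rho$ and let $D \geq 2R$ be the degree of the covering. Lifting the universal covering of $\mathcal{A}$ gives a holomorphic map $g$ on the strip $|\re \zeta - \zeta_0|<4R$ with
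\[
f^n(g(\zeta)) \ = \ x+e^\zeta,
\]
and $g(\zeta)=g(\zeta')$ only if $\zeta-\zeta' \in 2\pi i D \mathbb{Z}$. So $g$ is univalent on $B(\zeta_0,4R)$. By Koebe's theorem, $|g'| \asymp a := |g'(\zeta_0)|$ on $B(\zeta_0,3R)$.

(i) Julia sets are uniformly perfect \cite{MR}. That is, there is $K>1$ such that $J$ meets $\{r \leq |w-x| \leq Kr\}$ whenever $x \in J$ and $Kr \leq \frac12 \diam J$. For large $R$, every point of $B(\zeta_0,2R)$ is therefore within distance $\log K + 2\pi$ of a point $\zeta \in B(\zeta_0,3R)$ with $x+e^\zeta \in J$, and hence with $g(\zeta) \in J$. The image $g(B(\zeta_0,2R))$ contains a disc of radius $aR/2$, and every point of this disc is at distance $\lesssim a$ from $J$. Letting $R \to \infty$ shows that $J$ is not porous.

(ii) Write $I$ for the integral. Let $Q$ be the rectangle $\zeta_0-R<\re \zeta \leq \zeta_0$, $-R \leq \im \zeta<R$. It contains $\lfloor R/\pi \rfloor$ disjoint half-open rectangles $Q'$ of height $2\pi$, each of which $\zeta \mapsto x+e^\zeta$ maps bijectively onto the domain of integration. We have $|(f^n)'(g(\zeta))| = |e^\zeta|/|g'(\zeta)|$, so conformality gives $\mu(g(Q')) \asymp a^h I$. Therefore
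\[
R \, a^h I \ \lesssim \ \mu(g(Q)) \ \lesssim \ (aR)^h. \qedhere
\]
\end{proof}

\subsection{Proof of Theorems \ref{tce} and \ref{equiv}} \label{tceproof}

Let $f$ be TCE. A \emph{chain} of length $n$ is a sequence $x_0, \dots, x_n$ in $J$ with $f(x_i)=x_{i-1}$. For $\rho \leq r_0$ let $W_i(\rho)$ be the component of $f^{-i}(B(x_0,\rho))$ containing $x_i$. It lies in a disc free of poles, so by induction and the argument principle it is simply connected. An index $1 \leq i \leq n$ is a \emph{$\rho$-pass} if $W_i(\rho)$ contains a critical point. Such a critical point lies in $J$, by the choice of $\eta$. We say that $f$ has \emph{bounded criticality} if there are $\delta>0$ and $k$ such that no chain has $k$ or more $\delta$-passes.

We need two standard estimates. First, with $\beta = \log\lambda/\log L$,
\begin{equation} \label{holder}
\diam W_i(\rho) \ \lesssim \ \rho^\beta.
\end{equation}
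Indeed, if $j$ is maximal with $L^j\rho \leq r_0$, then $f^{i+j}(W_i(\rho)) \subseteq B(f^j(x_0),r_0)$, and (\ref{shrink}) applies. The second estimate is due to Przytycki \cite{P1}. For a critical point $\omega \in J$, $n \geq 1$ and small $\varepsilon$,
\begin{equation} \label{return}
z, f^n(z) \in B(\omega,\varepsilon) \quad \Longrightarrow \quad n \gtrsim \log(1/\varepsilon).
\end{equation}
Indeed, $f^n(B(\omega,3\varepsilon))$ lies in a disc of radius $\lesssim \varepsilon^2 L^{n}$ as long as this quantity is small. If that radius were below $\varepsilon/2$, then $f^n$ would map $B(\omega,3\varepsilon)$ into itself, which is impossible for $\omega \in J$.

The next lemma is the key step. It produces chains with many passes at one radius, and hardly any more at a much larger radius.

\begin{lma} \label{minimal}
Suppose $f$ does not have bounded criticality. There is $N_0$ such that, for every $k$ and all small $\delta$, some chain has at least $k$ $\delta$-passes and at most $k+N_0$ $\sqrt{\delta}$-passes.
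\end{lma}

\begin{proof}
Among all chains with at least $k$ $\delta$-passes choose one of minimal length $n$. Let $q \geq 1$ be least with $C_0\lambda^{-q}<\delta$, so that $q \lesssim \log(1/\delta)$.

If $n>q$, then $W_q(\sqrt\delta) \subseteq B(x_q,\delta)$ by (\ref{shrink}). Every $\sqrt\delta$-pass $i>q$ therefore gives a $\delta$-pass of the shorter chain $x_q, \dots, x_n$. By minimality there are fewer than $k$ of these.

Suppose next that $i<i' \leq q$, and that $W_i(\sqrt\delta)$ and $W_{i'}(\sqrt\delta)$ contain the same critical point. By (\ref{holder}), both $x_{i'}$ and $x_i = f^{i'-i}(x_{i'})$ are at distance $\lesssim \delta^{\beta/2}$ from it. Hence $i'-i \gtrsim \log(1/\delta)$ by (\ref{return}). So each critical point accounts for a bounded number of $\sqrt\delta$-passes $i \leq q$.
\end{proof}

\begin{lma} \label{tceannuli}
Suppose $f$ does not have bounded criticality. Then for every $R \geq 4$ there is an $R$-annulus with $\rho=e^{-j_1}$, $j_1 \in \mathbb{N}$, such that $B(x,e^{-j})$ is $\kappa$-good for at least half of the integers $j \in [j_1,j_1+R)$.
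\end{lma}

\begin{proof}
Fix $k$ with $2^k \geq 2R$. Let $T$ be large, take the chain from Lemma \ref{minimal} with $\delta=e^{-T}$, and put $x=x_0$. The map $f^n$ has at most $N=(2d-2)(k+N_0)$ critical values on $W_n(\sqrt\delta)$, and $N$ does not depend on $T$.

The interval $[T/2,T]$ contains at least $T/(2R)-2$ disjoint blocks $[j_1,j_1+R)$ with $j_1 \in \mathbb{N}$. By Lemma \ref{goodscales}, at most $T/(4R)$ of them have fewer than half of their discs $\kappa$-good. To each block associate the annulus
\[
\mathcal{A} \ = \ \{e^{-j_1-4R}<|w-x|<e^{-j_1+4R}\}.
\]
For all but at most $9(N+2)$ blocks, $\mathcal{A}$ lies in $\{\delta<|w-x|<\sqrt\delta\}$ and contains none of the critical values. So for large $T$ some block has all of these properties.

For this block let $W = W_n(e^{-j_1+4R})$. It contains $W_n(\delta)$, so the proper map $f^n$ from $W$ onto $B(x,e^{-j_1+4R})$ has degree at least $2^k$. This map is unbranched over $\mathcal{A}$, and it remains to show that the preimage of $\mathcal{A}$ in $W$ is connected. Identify $W$ with $\D$. By properness the preimage contains a collar $\{s<|z|<1\}$. Each component of the preimage maps onto $\mathcal{A}$, so it leaves every compact subset of $\D$ and meets this collar. Hence there is only one component.
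\end{proof}

\begin{prop} \label{bounded}
If $\HH^h(J)>0$, or if $J$ is porous, then $f$ has bounded criticality.
\end{prop}

\begin{proof}
Suppose that criticality is unbounded. By Lemmas \ref{tceannuli} and \ref{annuli}(i), $J$ is not porous.

Suppose also that $\mu=\HH^h|_J$ is non-zero. By Theorem \ref{content}, $\mu$ is $h$-conformal and $\mu(E) \lesssim \diam(E)^h$ for all $E$. Combining this with (\ref{lower}), we can fix an integer $l$ such that
\[
\mu\big(\{ e^{-j-l} \leq |w-x| < e^{-j} \}\big) \ \gtrsim \ e^{-jh}
\]
whenever $B(x,e^{-j})$ is $\kappa$-good. Each point lies in at most $l$ of these annuli. For the $R$-annulus of Lemma \ref{tceannuli}, the integral in Lemma \ref{annuli}(ii) is therefore $\gtrsim R/2-l$. Thus $R/2-l \lesssim R^{h-1}$ for all $R$, which is impossible because $h<2$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{tce} and \ref{equiv}]
We first show that a recurrent critical point $\omega \in J$ rules out bounded criticality. Start from $B(\omega,\delta)$. If $W$ is a pullback of this disc containing $\omega$, then $f^n(\omega) \in W$ for some $n \geq 1$. The component of $f^{-n}(W)$ containing $\omega$ is then a pullback with at least one more pass. So Proposition \ref{bounded} shows that each of (1) and (5) implies (2).

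By (B), (2) implies (1). Also (3) implies (4), and (4) implies (5) since $h<2$. It remains to prove that (1) implies (3). The upper bound comes from Theorem \ref{content}. For the lower bound it suffices, by (\ref{lower}), to show that all small discs centred in $J$ are $\kappa'$-good for a fixed $\kappa'$.

Take $\delta \leq r_0$ and $k$ from the definition of bounded criticality, which holds by Proposition \ref{bounded}. Let $x \in J$ and $r<\delta/L$, and let $n$ be least with $f^n(B(x,r)) \not\subseteq B(f^n(x),\delta/L)$. Then $B(x,r)$ lies in a component $W$ of $f^{-n}(B(f^n(x),\delta))$. Let $\psi:\D \to W$ be conformal with $\psi(0)=x$. The function $(f^n \circ \psi - f^n(x))/\delta$ is a Blaschke product of degree at most $d^k$ which fixes $0$.

By the Schwarz lemma, $B(x,r)$ contains a point $\psi(w)$ with $|w| \geq 1/L$. Koebe's theorem then gives $r \gtrsim |\psi'(0)|$, and so $B(x,r/2) \supseteq \psi(B(0,\alpha))$ for a constant $\alpha>0$. Some point of $B(0,\alpha)$ is at a definite distance from all the zeros of the Blaschke product, and there its modulus is $\gtrsim 1$. Hence $B(x,r)$ is $\kappa'$-good for a uniform $\kappa'$.
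\end{proof}

\subsection{Proof of Theorem \ref{nonporous}} \label{realproof}

Let $f=f_c$, where $c$ is real and $0 \in J$ is recurrent. There are two cases.
\\ \\
\emph{Case 1: $f$ is at most finitely renormalisable.} Consider the principal nest $V^0 \supset V^1 \supset \cdots \ni 0$ of the last renormalisation of $f$, see \cite[\S 3]{L2}. The $V^n$ are topological discs, and $V^{n+1}$ is the component containing $0$ of the domain of the first return map to $V^n$. This return map sends $V^{n+1}$ onto $V^n$ with degree two, and sends every other component onto $V^n$ univalently. Lyubich \cite[Theorem III]{L2} proved that the moduli of the annuli $A_n = V^n \setminus \overline{V^{n+1}}$ are unbounded.

Let $q$ be the first return time of $0$ to $V^{n+1}$. Pull $V^n$ back along the orbit $0, f(0), \dots, f^q(0)$ to obtain a disc $U \subseteq V^{n+1}$. The intermediate visits of this orbit to $V^n$ lie outside $V^{n+1}$. So $f^q : U \to V^n$ has degree two, and its only critical value $f^q(0)$ lies in $V^{n+1}$. The preimage of $V^{n+1}$ in $U$ is $V^{n+2}$. Consequently every essential subannulus of $A_n$ is double covered, without branching, by an essential subannulus of $A_{n+1}$. Iterating, it is covered with degree $2^k$ by a subannulus of $A_{n+k}$, for every $k$.

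An annulus of large modulus surrounding $0$ contains an essential round annulus centred at $0$ whose modulus is smaller by at most a constant, see \cite[Theorem 2.1]{Mc1}. Hence $R$-annuli exist for all $R$, and Lemma \ref{annuli}(i) completes this case.
\\ \\
\emph{Case 2: $f$ is infinitely renormalisable.} We use the unbranched complex bounds for real quadratic polynomials \cite{LvS,LY}. Together with the compactness of quadratic-like maps of definite modulus \cite[Theorem 5.8]{Mc1}, they give the following statement. There are $\varepsilon_0 \in (0,1)$, $C_1 \geq 2$, and small Julia sets $K \ni 0$ of arbitrarily small diameter $r$, with $f^q(K)=K$ where $q$ is the period, such that on the $\varepsilon_0 r$-neighbourhood $\mathcal{N}$ of $K$:
\begin{itemize}
\item $|(f^q)'| \leq C_1$,
\item every point whose $f^q$-orbit stays in $\mathcal{N}$ belongs to $K$,
\item $P \cap \mathcal{N} \subseteq K$.
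\end{itemize}
Put $\varepsilon_1 = \varepsilon_0/(2C_1)$, and let $z \notin J$ with $|z|<\varepsilon_1 r$. Under $f^q$ the distance to $K$ grows by a factor of at most $C_1$ at each step, until the orbit leaves $\mathcal{N}$. So some iterate $z_k=f^k(z)$ has $\varepsilon_1 r \leq \dist(z_k,K) \leq \varepsilon_0 r/2$, and therefore
\begin{equation} \label{visit}
\varepsilon_1 r \ \leq \ \dist(z_k,P) \ \leq \ |z_k| \ \leq \ 2r.
\end{equation}
Here we used that $0 \in P$, by recurrence. Now use many sets $K$, of very different sizes. We see that for every $N$, each $z \notin J$ close enough to $0$ has at least $N$ times $k$ for which (\ref{visit}) holds with some $r \leq 1/2$.

Suppose that $J$ is porous. Then $J$ has zero area, so $f$ is thin by the argument in Section \ref{ahlfors}. Since $0$ is recurrent and not periodic, there are arbitrarily small $v \in P \setminus \{0\}$. Porosity gives $z'$ with $|z'| \leq |v|$ and $\dist(z',J) \asymp |v|$. Choose $n$ with $f^n(z') \in X$. By Lemma \ref{cells}, $|(f^n)'(z')| \asymp 1/|v|$.

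The branch of $f^{-n}$ sending $f^n(z')$ to $z'$ is univalent on $B(f^n(z'),1)$. Apply it to a point within distance $1/4$ of $f^n(z')$ whose imaginary part has modulus at least $1/4$. By Koebe's theorem we obtain $z \notin J$ such that, with $z_k=f^k(z)$,
\begin{equation} \label{hole}
|z| \lesssim |v|, \qquad |(f^n)'(z)| \lesssim 1/|v|, \qquad |\im z_n| \geq 1/4,
\end{equation}
and $|z_k|>1$ for all $k \geq n$.

We compare two estimates along this orbit. As $c$ is real, $\im z_{k+1} = 2 \re z_k \im z_k$, and so for $k<n$
\begin{equation} \label{heights}
|\im z_n| \ = \ |\im z_k| \, |(f^{n-k})'(z_k)| \prod_{j=k}^{n-1} \frac{|\re z_j|}{|z_j|}.
\end{equation}
Taking $k=0$ and using (\ref{hole}) gives
\begin{equation} \label{product}
\prod_{j=0}^{n-1} \frac{|\re z_j|}{|z_j|} \ \gtrsim \ 1.
\end{equation}
For general $k$, (\ref{hole}) and (\ref{heights}) give $|\im z_k| \gtrsim |v| \, |(f^k)'(z)|$.

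For the second estimate, let $\varrho$ be the density of the hyperbolic metric of $\C \setminus P$. Comparison with $\C \setminus \{0,v\}$ shows that $\varrho(z) \gtrsim 1/|v|$. The map $f:\C \setminus f^{-1}(P) \to \C \setminus P$ is a covering and $P \subseteq f^{-1}(P)$, so $f$ does not contract this metric. Hence
\[
\frac{2}{\dist(z_k,P)} \ \geq \ \varrho(z_k) \ \geq \ \frac{\varrho(z)}{|(f^k)'(z)|} \ \gtrsim \ \frac{1}{|v| \, |(f^k)'(z)|}.
\]
Together the two estimates show that $|\im z_k| \gtrsim \dist(z_k,P)$ for all $k<n$.

At each time $k$ satisfying (\ref{visit}) we therefore have $|\im z_k| \gtrsim |z_k|$, so the corresponding factor in (\ref{product}) is at most some constant less than $1$. The number of such times tends to infinity as $v \to 0$. This contradicts (\ref{product}), and so $J$ is not porous. \hfill \qed

\begin{thebibliography}{99}
\small

\bibitem{AKT} J.~Angelevska, A.~K\"aenm\"aki and S.~Troscheit. Self-conformal sets with positive Hausdorff measure, \emph{Bull. Lond. Math. Soc.} \textbf{52} (2020).

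\bibitem{AL} A.~Avila and M.~Lyubich. Hausdorff dimension and conformal measures of Feigenbaum Julia sets, \emph{J. Amer. Math. Soc.} \textbf{21} (2008).

\bibitem{AM} A.~Avila and C.~G.~Moreira. Statistical properties of unimodal maps: the quadratic family, \emph{Ann. of Math.} \textbf{161} (2005).

\bibitem{B} C.~J.~Bishop. Minkowski dimension and the Poincar\'e exponent, \emph{Michigan Math. J.} \textbf{43} (1996).

\bibitem{DU1} M.~Denker and M.~Urba\'nski. On Sullivan's conformal measures for rational maps of the Riemann sphere, \emph{Nonlinearity} \textbf{4} (1991).

\bibitem{DU2} M.~Denker and M.~Urba\'nski. Geometric measures for parabolic rational maps, \emph{Ergodic Theory Dynam. Systems} \textbf{12} (1992).

\bibitem{DS} A.~Dudko and S.~Sutherland. On the Lebesgue measure of the Feigenbaum Julia set, \emph{Invent. Math.} \textbf{221} (2020).

\bibitem{FF} \'A.~Farkas and J.~M.~Fraser. On the equality of Hausdorff measure and Hausdorff content, \emph{J. Fractal Geom.} \textbf{2} (2015).

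\bibitem{GS1} J.~Graczyk and G.~\'Swi\k{a}tek. Harmonic measure and expansion on the boundary of the connectedness locus, \emph{Invent. Math.} \textbf{142} (2000).

\bibitem{GS2} J.~Graczyk and G.~\'Swi\k{a}tek. Lyapunov exponent and harmonic measure on the boundary of the connectedness locus, \emph{Int. Math. Res. Not.} (2015).

\bibitem{GS3} J.~Graczyk and G.~\'Swi\k{a}tek. Fine structure of connectedness loci, \emph{Math. Ann.} \textbf{369} (2017).

\bibitem{LvS} G.~Levin and S.~van Strien. Local connectivity of the Julia set of real polynomials, \emph{Ann. of Math.} \textbf{147} (1998).

\bibitem{Lu} J.~Luukkainen. Assouad dimension: antifractal metrization, porous sets, and homogeneous measures, \emph{J. Korean Math. Soc.} \textbf{35} (1998).

\bibitem{L1} M.~Lyubich. On the Lebesgue measure of the Julia set of a quadratic polynomial, Stony Brook IMS preprint (1991).

\bibitem{L2} M.~Lyubich. Dynamics of quadratic polynomials, I--II, \emph{Acta Math.} \textbf{178} (1997).

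\bibitem{LY} M.~Lyubich and M.~Yampolsky. Dynamics of quadratic polynomials: complex bounds for real maps, \emph{Ann. Inst. Fourier} \textbf{47} (1997).

\bibitem{MR} R.~Ma\~n\'e and L.~F.~da Rocha. Julia sets are uniformly perfect, \emph{Proc. Amer. Math. Soc.} \textbf{116} (1992).

\bibitem{Ma} P.~Mattila. \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge University Press, 1995.

\bibitem{Mc1} C.~T.~McMullen. \emph{Complex dynamics and renormalization}, Princeton University Press, 1994.

\bibitem{Mc2} C.~T.~McMullen. \emph{Renormalization and 3-manifolds which fiber over the circle}, Princeton University Press, 1996.

\bibitem{Mc3} C.~T.~McMullen. Self-similarity of Siegel disks and Hausdorff dimension of Julia sets, \emph{Acta Math.} \textbf{180} (1998).

\bibitem{P1} F.~Przytycki. Lyapunov characteristic exponents are nonnegative, \emph{Proc. Amer. Math. Soc.} \textbf{119} (1993).

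\bibitem{P2} F.~Przytycki. Iterations of holomorphic Collet--Eckmann maps: conformal and invariant measures, \emph{Trans. Amer. Math. Soc.} \textbf{350} (1998).

\bibitem{PRL} F.~Przytycki and J.~Rivera-Letelier. Statistical properties of topological Collet--Eckmann maps, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{40} (2007).

\bibitem{PRS} F.~Przytycki, J.~Rivera-Letelier and S.~Smirnov. Equivalence and topological invariance of conditions for non-uniform hyperbolicity in the iteration of rational maps, \emph{Invent. Math.} \textbf{151} (2003).

\bibitem{PR} F.~Przytycki and S.~Rohde. Porosity of Collet--Eckmann Julia sets, \emph{Fund. Math.} \textbf{155} (1998).

\bibitem{RL} J.~Rivera-Letelier. The maximal entropy measure detects non-uniform hyperbolicity, \emph{Math. Res. Lett.} \textbf{17} (2010).

\bibitem{Sm} S.~Smirnov. Symbolic dynamics and Collet--Eckmann conditions, \emph{Int. Math. Res. Not.} (2000).

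\bibitem{Su} D.~Sullivan. Conformal dynamical systems, in \emph{Geometric dynamics}, Lecture Notes in Math. \textbf{1007}, Springer, 1983.

\bibitem{U} M.~Urba\'nski. Rational functions with no recurrent critical points, \emph{Ergodic Theory Dynam. Systems} \textbf{14} (1994).

\end{thebibliography}

\end{document}
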